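# Embedding weakly pseudoconvex CR manifolds: a necessary and sufficient condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boutet de Monvel embedded compact strictly pseudoconvex CR manifolds of dimension at least five. Fritsch, Herrmann and Hsiao extended his theorem equivariantly to higher codimension. We allow the Levi form to be semidefinite and replace strictness by a necessary and sufficient condition: the existence of a function that is strictly plurisubharmonic in the Levi-null directions. In particular, every compact pseudoconvex CR manifold of hypersurface type, of finite D'Angelo type and of dimension at least five, embeds in some $\mathbb C^N$.

## 1. Introduction

### 1.1. Setting

Let $X$ be a compact smooth manifold without boundary, of dimension $2n+1+d$ with $n\ge1$ and $d\ge0$, carrying a CR structure $T^{1,0}X$ of rank $n$. A compact Lie group $G$ of dimension $d$ acts by CR automorphisms, and
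$$\mathbb CTX=T^{1,0}X\oplus T^{0,1}X\oplus\mathbb CT\oplus\mathbb C\underline{\mathfrak g}.\tag{1}$$
Here $\underline{\mathfrak g}$ is the tangent bundle of the orbits and $T$ is a real invariant vector field. All stabilizers are therefore finite. When $G=\{1\}$, $X$ is of hypersurface type.

Let $\theta$ be the 1-form with $\theta(T)=1$ that kills the other summands of (1). For a real function $\Phi$, let $\partial_b\Phi$ and $\bar\partial_b\Phi$ be the components of $d\Phi$ along the first two summands. On $T^{1,0}X$ define the Levi form and the Hessian by
$$\mathcal L(Z,W)=-i\,d\theta(Z,\bar W),$$
$$\mathcal H_\Phi(Z,W)=d(\bar\partial_b\Phi-\partial_b\Phi)(Z,\bar W)=(Z\bar W+\bar WZ)\Phi+(\partial_b\Phi-\bar\partial_b\Phi)([Z,\bar W]).$$

**We assume throughout that $X$ is pseudoconvex: $\mathcal L\ge0$.** A vector $Z$ is *null* if $\mathcal L(Z,Z)=0$. On null vectors, $\mathcal H_\Phi$ does not depend on $T$.

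**Definition.** A *Levi weight* is a real invariant $\varphi\in C^\infty(X)$ with $\mathcal H_\varphi(Z,Z)>0$ for every null vector $Z\neq0$.

If $\mathcal L>0$, then $\varphi=0$ is a Levi weight.

A *CR embedding* into a complex vector space $V$ is a smooth injective map $F$ whose complex-linear differential $dF:\mathbb CT_pX\to V$ has kernel exactly $T^{0,1}_pX$ at every $p$. Such an $F$ is a smooth embedding, and it identifies the CR structure of $X$ with the one induced by $V$.

### 1.2. Previous results

Boutet de Monvel [BdM] proved embeddability when $G=\{1\}$, $\mathcal L>0$ and $n\ge2$. Fritsch, Herrmann and Hsiao [FHH] proved equivariant embeddability for $d\ge1$, again when $\mathcal L>0$ and $n\ge2$. They do not assume $T$ invariant, but reduce to that case by averaging. Later results in higher codimension assume a transversal CR action, together with strict pseudoconvexity or a positive line bundle [FH, HY].

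For degenerate Levi forms, the best results I know are the following.

- Christ [Chr] embedded compact three-dimensional pseudoconvex manifolds of finite type on which $\bar\partial_b$ has closed range. Hsiao and Savale [HS] gave an equivariant embedding in dimension three, for finite type and a transversal CR circle action.
- Cho [Cho] realized pseudoconvex manifolds of finite type locally as hypersurfaces, in dimension at least seven and with at most one degenerate Levi eigenvalue.
- For $G=\{1\}$ and $n\geq2$, a Levi weight gives closed range and smooth solvability for $\bar\partial_b$. This is due to Nicoara [Ni] for embedded manifolds and to Khanh and Raich [KR] for abstract ones, following Kohn [Ko]. These results do not produce an embedding.

### 1.3. New results

Representations are finite-dimensional and unitary. "Flat" means vanishing to infinite order.

**Theorem 1.** *Let $n\ge2$. The following are equivalent.*

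**(a)** *$X$ has a Levi weight.*

**(b)** *The invariant smooth CR functions separate the $G$-orbits.*

**(c)** *There is an equivariant CR embedding of $X$ into a representation $V$ whose component in $V^G$ separates the orbits.*

**(d)** *Let $Y$ be a finite union of orbits, $V$ a representation, and $g:X\to V$ a smooth equivariant map with $\bar\partial_bg$ flat on $Y$. For every $m$, some smooth equivariant CR map $X\to V$ has the same $m$-jet as $g$ on $Y$.*

*The equivalence also holds for $n=1$ if, for every $V$, the maximal $L^2$ extension of $\bar\partial_b$ on equivariant maps $X\to V$ has closed range.*

**Theorem 2.** *If all but countably many orbits consist of points of finite D'Angelo type, then $X$ has a Levi weight.*

The type is that of the CR structure transverse to the orbits; see §6.

The main theorem of [FHH] follows from the case $\mathcal L>0$ of (a)$\Rightarrow$(c). Theorem 1 places no restriction on the rank of $\mathcal L$ or on the type, and $\mathcal L$ may vanish on open sets. To my knowledge the result is new even without a group.

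**Corollary 3.** *Let $X$ be compact, pseudoconvex and of hypersurface type.*

1. *If $\dim X\ge5$, then $X$ has a CR embedding in some $\mathbb C^N$ if and only if it has a Levi weight. This is always so when $X$ has finite type.*
2. *If $\dim X=3$, then $X$ has a CR embedding in some $\mathbb C^N$ if and only if it has a Levi weight and $\bar\partial_b$ has closed range in $L^2$.*

The necessity of closed range in part 2 is due to Baracco [Ba].

**Corollary 4.** *Let $X$ be as in Corollary 3(1), with a Levi weight. Every smooth complex vector bundle $E\to X$ with a partial connection $\bar\partial_E$ satisfying $\bar\partial_E^2=0$ is spanned by its global smooth CR sections. In particular it has local CR frames.*

Separation of orbits cannot be omitted from (c) when $d>0$. The product $S^1\times S^{2n+1}$, with the Hopf action on the sphere, embeds equivariantly. It has $\mathcal L=0$, and hence no Levi weight.

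As in [BdM], we construct almost CR functions and then correct them. The correction (§§3–4) adapts the method of [Ko, Ni, KR]. The new step is the construction (§5), since Gaussian peak functions are no longer available. We run a wave packet of frequency $1/h$ through a weighted heat flow for a bounded time. The weight is $\log(1/h)\,\varphi$ plus a regularized logarithmic pole, as in the Hörmander–Bombieri method. The first term makes the error decay by any prescribed power of $h$, and the second preserves the jet.

## 2. Preliminaries

We use the standard calculus of the classes $\Psi^k_{1,0}$ and $\Psi^k_{1,1/2}$ [Ta]. Its operations preserve bounded families. Fixed pseudodifferential operators are classical.

Fix an invariant metric making (1) orthogonal, a representation $V$, and an invariant unitary connection $\nabla$ on $\Lambda^{0,*}\otimes V$. Let $\mathcal E^q$ be the space of smooth invariant $V$-valued $(0,q)$-forms. Thus $\mathcal E^0$ consists of the equivariant maps. Put $\mathcal O=\mathcal E^0\cap\ker\bar\partial_b$. With $\Delta=\nabla^*\nabla$ and $\lambda\ge1$, set
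$$\|u\|_{k,\lambda}=\|(\lambda^2+\Delta)^{k/2}u\|,\qquad \|u\|_k=\|u\|_{k,1}.$$
For real invariant $\Phi$ put
$$\bar\partial_\Phi=e^{-\Phi}\bar\partial_be^{\Phi},\qquad D_\Phi=\bar\partial_\Phi+\bar\partial_\Phi^*.$$

Let $T_1,\dots,T_d$ be the operators by which a basis of $\mathfrak g$ acts on $V$-valued forms. They kill $\mathcal E^q$. Put $\Sigma^\pm=\pm\mathbb R_{>0}\theta$ and $\Sigma=\Sigma^+\cup\Sigma^-$. The principal symbol of $D_0$ vanishes on $\Sigma$. The operator
$$\mathsf L_0=D_0^2-\textstyle\sum_a T_a^2$$
has scalar principal symbol and is elliptic off $\Sigma$.

Fix degree-preserving operators $P_\pm$ of order zero with scalar principal symbols, microlocally equal to $I$ near $\Sigma^\pm$ and microsupported in $\{\pm\xi(T)>0\}$. By averaging, we make them commute with $G$. Fix also a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$.

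By compactness, a Levi weight can be rescaled and shifted so that, for some constants $A,\beta\ge1$,
$$\mathcal H_\varphi+A\mathcal L\ge1,\qquad 0\le\varphi\le\beta.\tag{2}$$

**Slices.** Let $p\in X$ have stabilizer $\Gamma$, and let $S$ be a small $\Gamma$-invariant ball through $p$, normal to the orbit. A neighbourhood of $Gp$ is $G\times_\Gamma S$. Projection along $\underline{\mathfrak g}$ gives $S$ a pseudoconvex CR structure of hypersurface type. Under this projection $\theta$, $T$, $\mathcal L$ and the Hessians of invariant functions correspond. Equivariant maps near $Gp$ correspond to $\Gamma$-equivariant maps on $S$, and $\bar\partial_b$ becomes the operator of $S$ plus a term of order zero.

For smooth $\zeta:S\to\mathbb C^k$ and a real function $\eta$ on $\mathbb C^k$, put $\mu=2\operatorname{Im}\sum\eta_{\bar a}T\bar\zeta_a$. Evaluating on each summand gives
$$(\bar\partial_b-\partial_b)(\eta\circ\zeta)=\zeta^*(\bar\partial\eta-\partial\eta)-i\mu\theta+2\sum(\eta_a\bar\partial_b\zeta_a-\eta_{\bar a}\partial_b\bar\zeta_a).$$
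Applying $d$, we get for $|Z|=1$
$$\mathcal H_{\eta\circ\zeta}(Z,Z)=2\sum\eta_{a\bar b}\,Z\zeta_a\overline{Z\zeta_b}+\mu\mathcal L(Z,Z)+O\big((|\nabla\eta|+|\nabla^2\eta|)(|\bar\partial_b\zeta|+|\nabla\bar\partial_b\zeta|)\big).\tag{3}$$
The implied constant is independent of $\eta$.

**Lemma 5.** *(i) If $g\in\mathcal E^0$ and $\bar\partial_bg(p)=0$, there is $\tilde g\in\mathcal E^0$ with the same 1-jet at $p$ and with $\bar\partial_b\tilde g$ flat at $p$.*

*(ii) After shrinking $S$, there is an embedding $\zeta=(z,w):S\to\mathbb C^n\times\mathbb C$ such that $\zeta(p)=0$, $\bar\partial_b\zeta$ is flat at $p$, $w$ is $\Gamma$-invariant, and*
$$dw_p=\theta_p,\qquad\operatorname{Im}w\ge-C|\zeta|^3.$$

*Proof.* (i) In suitable coordinates on $S$, the principal part of $\bar\partial_b$ frozen at $p$ is the standard $\bar\partial_z$ on $\mathbb C^n\times\mathbb R$. Suppose the leading Taylor term of $\bar\partial_bg$ has degree $k\ge1$. It is $\bar\partial_z$-closed because $\bar\partial_b^2=0$. So it is $\bar\partial_z$ of a homogeneous polynomial of degree $k+1$, which we subtract from $g$. Iterate, apply Borel's lemma, average over $\Gamma$, and cut off.

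(ii) The same iteration, without averaging, gives an embedding $\zeta$ with $\zeta(p)=0$, $dw_p=\theta_p$ and $\bar\partial_b\zeta$ flat. Subtracting from $w$ a holomorphic quadratic polynomial in $\zeta$, we arrange
$$\operatorname{Im}w=\sum c_{jk}z_j\bar z_k+O(|\zeta|^3).$$
Formula (3) with $\eta=\operatorname{Im}w$ gives $2(c_{jk})=\mathcal L_p\ge0$. Finally, averaging $w$ over $\Gamma$ preserves all the stated properties. ∎

## 3. Two estimates

**Lemma 6.** *There is a constant $C$ with the following property. If $\Phi$ is real and invariant and $\mathcal H_\Phi+\nu\mathcal L\ge t$, with $\nu\ge1$ and $t\ge0$, then*
$$t\|P_\pm u\|^2\le\|D_{\pm\Phi}P_\pm u\|^2+C\|u\|^2+C\nu^3\|u\|_{-1}^2.\tag{4}$$
*The upper sign holds for $u\in\mathcal E^1$. The lower sign holds for $u\in\mathcal E^0$, and also for $u\in\mathcal E^1$ if $n\ge2$.*

*Proof.* All constants below are independent of $\Phi$. Let $v\in\mathcal E^1$. For a partition of unity $\sum\phi_i^2=1$ we have
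$$\textstyle\sum_i\|D_\Phi\phi_iv\|^2=\|D_\Phi v\|^2+O(\|v\|^2),$$
because the cross terms cancel. We may therefore compute in a local orthonormal frame $L_j$ of $T^{1,0}X$. By invariance, derivatives of the components of $\phi_iv$ along $\underline{\mathfrak g}$ are $O(|v|)$.

Put $A_j=\bar L_j+\bar L_j\Phi$ and $A_j'=L_j-L_j\Phi$. Up to terms of order zero independent of $\Phi$, we have $A_j^*=-A_j'$, the components of $\bar\partial_\Phi v$ are $A_jv_k-A_kv_j$, and $\bar\partial_\Phi^*v=-\sum A_j'v_j$. Integration by parts gives
$$\|D_\Phi v\|^2=\sum\|A_jv_k\|^2+\operatorname{Re}\sum([A_j',A_k]v_j,v_k)+\mathcal R,$$
$$\|A_jv_k\|^2=\|A_j'v_k\|^2-\operatorname{Re}([A_j',A_j]v_k,v_k)+\mathcal R.$$
Here $\mathcal R$ denotes $O(\|v\|^2)$ plus terms $(cA_jv_k,v_l)$ and $(cA'_jv_k,v_l)$ and their conjugates, with fixed smooth $c$. After one more integration by parts, $\mathcal R$ can be absorbed up to $C\|v\|^2$ by either $\sum\|A_jv_k\|^2$ or $\sum\|A_j'v_k\|^2$.

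The definitions of $\mathcal L$ and $\mathcal H_\Phi$ give
$$[A_j',A_k]=\mathcal L_{jk}(-iT)+(\mathcal H_\Phi)_{jk},$$
modulo combinations, with fixed coefficients, of the $A_l$, the $A_l'$ and vector fields in $\underline{\mathfrak g}$. With $\tau=-i\nabla_T$, we conclude that
$$\|D_\Phi v\|^2+C\|v\|^2\ge\operatorname{Re}((\mathcal L\tau+\mathcal H_\Phi)v,v),$$
$$\|D_{-\Phi}v\|^2+C\|v\|^2\ge\operatorname{Re}((-\mathcal L^\flat\tau+\mathcal H_\Phi^\flat)v,v),$$
where $\mathcal M^\flat=\operatorname{tr}\mathcal M-\mathcal M$. The second inequality holds in the same way for $v\in\mathcal E^0$, with $\mathcal M^\flat=\operatorname{tr}\mathcal M$. In degree $q\in\{0,1\}$, the map $\mathcal M\mapsto\mathcal M^\flat$ is monotone and sends $I$ to $(n-q)I$.

It remains to show that, for a fixed Hermitian $\mathcal M\ge0$ and $v=P_\pm u$,
$$\operatorname{Re}(\mathcal M(\pm\tau-\nu)v,v)\ge-C\|u\|^2-C\nu^3\|u\|_{-1}^2.$$
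Choose a scalar symbol $a\ge c\langle\xi\rangle$ of order one that equals $\pm\xi(T)$ for large $\xi$ near the microsupport of $P_\pm$. Then $(\pm\tau-\operatorname{Op}a)P_\pm$ has order zero. Write
$$a-\nu=b_\nu-\nu\chi(a/\nu),\qquad b_\nu=a-\nu(1-\chi(a/\nu)).$$
The symbols $b_\nu$ are bounded in $S^1_{1,0}$ and satisfy $b_\nu\ge a/2$. Thus $\mathcal M\operatorname{Op}b_\nu$ differs from the nonnegative operator $(\operatorname{Op}\sqrt{b_\nu})^*\mathcal M\operatorname{Op}\sqrt{b_\nu}$ by a family bounded on $L^2$. Finally, $\nu^{-2}\chi(a/\nu)$ is bounded in $S^{-2}_{1,0}$, which accounts for the last term. ∎

Now let $D=D_0+B$, with $B$ symmetric, invariant and of order zero. The symmetric hyperbolic equation $\partial_ru=iDu$ defines a unitary group preserving $C^\infty$. Hence $D$ and $D^2$ are essentially self-adjoint on smooth sections [Che].

**Lemma 7.** *For even $k\ge0$ there is $c_k$, independent of $B$ and $\lambda$, such that the bound $\|[(\lambda^2+\Delta)^{k/2},B]u\|\le b\|u\|_{k,\lambda}$ implies*
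$$\|e^{-sD^2}u\|_{\pm k,\lambda}\le2e^{(c_k+b)^2s}\|u\|_{\pm k,\lambda}\qquad(s\ge0).$$
*That bound holds in each of the following cases:*

*(i) $B$ is fixed, $b=1$, and $\lambda$ is large enough;*

*(ii) $B$ is a bundle map with $|\nabla^jB|\le C_j\lambda^j$ for $j\ge1$, and $b$ depends only on $k$ and the $C_j$.*

*Proof.* Since $[\Delta^j,D_0]$ has order $2j$, the commutator bound holds for $D_0$ with a constant $c_k$. Gronwall's inequality bounds $e^{irD}$ by $e^{(c_k+b)|r|}$ in $\|\cdot\|_{k,\lambda}$, and by duality in $\|\cdot\|_{-k,\lambda}$. Now use
$$e^{-sD^2}=(4\pi s)^{-1/2}\int_{\mathbb R} e^{-r^2/4s}e^{irD}\,dr.$$
In case (i), $[\Delta^j,B]$ has order $2j-1$, so one can take $b=O(1/\lambda)$. Case (ii) follows from the Leibniz rule, since every term of the commutator differentiates $B$. ∎

In our applications $D=\delta+\delta^*$, where $\delta$ is a conjugate of $\bar\partial_b$. Then $D^2$ preserves degree and commutes with $\delta$. By uniqueness for the heat equation, so does $e^{-sD^2}$.

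## 4. Correcting almost CR maps

**Proposition 8.** *Suppose $X$ has a Levi weight. If $n=1$, assume also the closed range hypothesis of Theorem 1. Then for every $j\ge0$,*
$$\inf_{f\in\mathcal O}\|u-f\|_j\le C_j\|\bar\partial_bu\|_{2j+2}\qquad(u\in\mathcal E^0).$$

*Proof.* **Step 1: a conjugated complex.** Let $\sigma$ be a real invariant symbol, homogeneous of degree zero and equal to $\pm1$ near $\Sigma^\pm$. For $t\ge1$ choose an invertible, invariant, degree-preserving $R\in\Psi^0$ with principal symbol $e^{-t\varphi\sigma}$. For instance, let $R_1$ have symbol $e^{-t\varphi\sigma/2}$, and add to $R_1^*R_1$ the projection onto its kernel. Put
$$\delta=R\bar\partial_bR^{-1},\qquad D=\delta+\delta^*,\qquad\Box=D^2,$$
acting on invariant forms. The operator $D-D_0$ has order zero.

With $W=Re^{\pm t\varphi}$ we have $\delta-\bar\partial_{\pm t\varphi}=[W-I,\bar\partial_{\pm t\varphi}]W^{-1}$. Near $\Sigma^\pm$ the operator $W-I$ has order $-1$, and the symbol of $\bar\partial_b$ vanishes on $\Sigma$. It follows that the operators
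$$(D-D_{\pm t\varphi})P_\pm,\qquad[D,P_\pm],\qquad I-P_+-P_-\tag{5}$$
have order zero, with principal symbols vanishing on $\Sigma$.

Call a sequence $u_i\in\mathcal E^q$ *singular* if $u_i\to0$ weakly in $L^2$ and $Du_i$ is bounded. If $Q\in\Psi^0$ is microsupported off $\Sigma$, ellipticity of $\mathsf L_0$ bounds $Qu_i$ in $H^1$, so $Qu_i\to0$ in $L^2$. By norm approximation modulo compact operators, the same holds whenever the principal symbol of $Q$ vanishes on $\Sigma$. This applies to (5). Also $\|u_i\|_{-1}\to0$. Hence (2) and (4) give
$$t\limsup\|P_\pm u_i\|^2\le C\limsup\big(\|Du_i\|^2+\|u_i\|^2\big)\tag{6}$$
in the degrees allowed by Lemma 6, with $C$ independent of $t$.

**Step 2: the spectrum.** Let $\mu^2$, with $\mu\ge0$, lie in the essential spectrum of $\Box$ in degree one. There is a singular sequence of unit vectors $f_i\in\mathcal E^1$ with $(\Box-\mu^2)f_i\to0$. If $n\ge2$, both signs of (6) apply, and they give $t\le C(1+\mu^2)$.

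If $n=1$ and $\mu>0$, then $u_i=\mu^{-1}Df_i\in\mathcal E^0$ is singular, $\|u_i\|\to1$, and $Du_i-\mu f_i\to0$. Therefore
$$\mu\|P_-f_i\|^2=(DP_-u_i,P_-f_i)+o(1)=(P_-u_i,DP_-f_i)+o(1)=\mu\|P_-u_i\|^2+o(1).$$
Applying (6) to $P_+f_i$ and to $P_-u_i$ again gives $t\le C(1+\mu^2)$. Moreover $\delta$ has closed range by hypothesis, so the spectrum of $\Box$ does not accumulate at $0$.

In either case, given $\kappa>0$, we can choose $t$ so that the spectral projection $\pi$ of $\Box$ in degree one, for the interval $(0,\kappa]$, has finite rank.

**Step 3: finite regularity.** Fix $k$. By Lemma 7(i), $e^{-s\Box}$ has norm at most $C_te^{\omega s}$ on $H^{2j+2}$ for $0\le j\le k$, where $\omega$ is independent of $t$. Choose $t$ as in Step 2 for $\kappa=\omega+2$.

Suppose first that $u\in\mathcal E^0$ and that $f=\delta u$ satisfies $\pi f=0$. Since $f\perp\ker\Box$, we have $\|e^{-s\Box}f\|\le e^{-\kappa s}\|f\|$. Interpolation gives
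$$\|e^{-s\Box}f\|_{j+1}\le Ce^{-s}\|f\|_{2j+2}\qquad(0\le j\le k).$$
So $v=\int_0^\infty\delta^*e^{-s\Box}f\,ds$ converges in $H^k$. It satisfies $\delta v=f$ and $\|v\|_j\le C\|f\|_{2j+2}$.

For general $u$, first subtract $\ell(\pi\delta u)$, where $\ell$ is a linear right inverse of $\pi\delta:\mathcal E^0\to\pi\delta\mathcal E^0$. The target is finite-dimensional, so every Sobolev norm of the subtracted term is $O(\|\delta u\|)$.

Let $Z^k$ be the space of equivariant CR maps of class $H^k$. Undoing the conjugation by $R$, we obtain a linear map $\mathcal S_k:\mathcal E^0\to Z^k$ with
$$\|u-\mathcal S_ku\|_j\le C_k\|\bar\partial_bu\|_{2j+2}\qquad(0\le j\le k).\tag{7}$$

**Step 4: smoothness.** Let $g_0\in Z^{2j+3}$. Approximate it in $H^{2j+3}$ by elements of $\mathcal E^0$ and apply (7). This shows that $g_0$ lies in the $H^j$-closure of $Z^k$ for every $k\ge j$. Given $\varepsilon>0$, we can therefore choose inductively $g_i\in Z^{2(j+i)+3}$ with $\|g_{i+1}-g_i\|_{j+i}<2^{-i}\varepsilon$. The limit belongs to $\mathcal O$. Thus $Z^{2j+3}$ lies in the $H^j$-closure of $\mathcal O$, and (7) with $k=2j+3$ finishes the proof. ∎

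## 5. Almost CR maps with prescribed jets

**Proposition 9.** *Let $n\ge1$, and suppose $X$ has a Levi weight. Let $Y$ and $g$ be as in Theorem 1(d), and let $m,l\ge0$. There are $U_h\in\mathcal E^0$ such that, as $h\to0$, $\|\bar\partial_bU_h\|_l\to0$ and the $m$-jet of $U_h-g$ on $Y$ tends to zero.*

*Proof.* We use two large parameters $N$ and $M$, chosen at the end in that order. Constants may depend on them, but not on $h$ or on the time $s\in[0,M]$. For sections, $O(h^\infty)$ refers to every Sobolev norm.

**Step 1: the weight.** Apply Lemma 5(ii) at one point of each orbit in $Y$. The functions $w$ and $\rho=\sum_{\gamma\in\Gamma}|\zeta\circ\gamma|^2$ extend invariantly to a neighbourhood of $Y$, where $\rho\asymp\operatorname{dist}(\cdot,Y)^2$. Extend $\rho$ to a smooth invariant function on $X$ that is positive off $Y$. With $\varphi$ as in (2), put
$$t=\log(1/h),\qquad\lambda=h^{-4/5},\qquad\Phi=t\varphi+N\log(\rho+h^{4/5}).$$

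Apply (3) to the map $(\zeta\circ\gamma)_{\gamma\in\Gamma}$ and the plurisubharmonic function $\eta=\log(|\cdot|^2+h^{4/5})$. Here $\mu=O(h^{-2/5})$. The error in (3) is bounded, because $|\nabla\eta|+|\nabla^2\eta|\le C/\rho$ and $\bar\partial_b\zeta$ is flat. Away from $Y$ the logarithm is bounded in $C^2$. Hence
$$\mathcal H_\Phi+\nu\mathcal L\ge t-C,\qquad\nu=Ch^{-2/5}.\tag{8}$$
We also have $|\nabla^j\Phi|\le C_jh^{-2j/5}$ for $j\ge1$. So the bundle map $B=D_\Phi-D_0$ satisfies
$$|\nabla^jB|\le C_j\lambda^{(j+1)/2}\qquad(j\ge0).\tag{9}$$
In particular, Lemma 7(ii) applies uniformly in $h$.

**Step 2: the wave packet.** Let $q$ be the Taylor polynomial of degree $m$ of $e^{-ix}$ at $0$. Put
$$u=\chi(h^{-2/3}\rho)\,e^{iw/h}q(w/h)\,g,\qquad f_0=e^{-\Phi}\bar\partial_bu.$$
Then $u\in\mathcal E^0$ has the same $m$-jet as $g$ on $Y$, and $\bar\partial_\Phi f_0=0$.

Write $y=\operatorname{Re}w$. Let $\mathcal A(a)$ be the class of families $e^{iy/h}b_h$ with
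$$\operatorname{supp}b_h\subset\{\rho\le3h^{2/3}\},\qquad|\nabla^jb_h|\le C_jh^{-a-2j/3}.$$
On this support, $\operatorname{Im}w\ge-Ch$ and $|\nabla\operatorname{Im}w|\le Ch^{1/3}$. Thus $|\nabla^je^{-\operatorname{Im}w/h}|\le C_jh^{-2j/3}$ there.

The terms of $f_0$ containing $\bar\partial_bw$ or $\bar\partial_bg$ are $O(h^\infty)$, by flatness. The remaining term differentiates the cutoff. It is supported in $\{\rho\ge h^{2/3}\}$, where $e^{-\Phi}\le h^{-2N/3}$. Therefore
$$f_0\in\mathcal A(a),\qquad a=m+1+2N/3.$$

The symbol of $D_0$ at $dy$ vanishes on $Y$, since $dy=\theta$ there. So it is $O(h^{1/3})$ on the support. Together with (9), this shows that $D_\Phi$ maps $\mathcal A(a')$ into $\mathcal A(a'+2/3)$ for every $a'$. Hence $f=f_0$ satisfies
$$\|D_\Phi^jf\|\le C_jh^{-a-2j/3}\quad(j\ge0),\qquad\|f\|_{k,\lambda}\le C_kh^{-a-k}\quad(k\in\mathbb Z).\tag{10}$$
For negative $k$, pair $f_0$ with a test section and integrate by parts $|k|$ times, using $dy\ne0$ and $h^{-2/3}\le\lambda$.

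On the support we have $dy(T)>1/2$ for small $h$, whereas $P_-$ is microsupported in $\{\xi(T)<0\}$. Each derivative of the amplitude costs only $h^{-2/3}$. Nonstationary phase therefore gives
$$P_-f_0=O(h^\infty).\tag{11}$$

Now put
$$f(s)=e^{-sD_\Phi^2}f_0\in\mathcal E^1,\qquad0\le s\le M.$$
The estimates (10) hold uniformly for $f=f(s)$. The first holds because the heat operator is a contraction commuting with $D_\Phi$. The second follows from Lemma 7(ii) and interpolation.

**Step 3: low frequencies are negligible.** Call a family $f$ *oscillating* if it satisfies the second estimate in (10) for some value of $a$. Fixed operators of order zero preserve this class, and so does $D_\Phi$, by (9). For $k\geq0$ this follows from $\|f\|_{k,\lambda}\asymp\|f\|_k+\lambda^k\|f\|$ and the Leibniz rule. For $k<0$ it follows by duality.

An oscillating family satisfies $\lambda^k\|f\|_{-k,\lambda}=O(h^{k/5-a})$ for every $k$. Its part at frequencies $O(\lambda)$ is thus $O(h^\infty)$. Splitting the spectrum of $\Delta$ at $\lambda^2$ gives
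$$\|f\|_{-k}\le\lambda^{-k}\|f\|+O(h^\infty)\qquad(k\ge0).\tag{12}$$
Likewise $f-\Pi f=O(h^\infty)$, where
$$\Pi=\textstyle\sum_i\phi_i\big(1-\chi(|D_x|/\lambda)\big)\phi_i$$
is formed from Fourier multipliers in charts, with $\sum\phi_i^2=1$.

These multipliers vanish for $|\xi|\le2\lambda$. By (9), the family $B\Pi$ is therefore bounded in $\Psi^{1/2}_{1,1/2}$. Put $D'=D_0+B\Pi$. On oscillating families, each power of $D'$ agrees with the same power of $D_\Phi$ up to $O(h^\infty)$.

**Step 4: $f(s)$ concentrates on $\Sigma$.** We claim that, for every fixed $Q\in\Psi^0$ microsupported off $\Sigma$,
$$Qf(s)=O(h^\infty).\tag{13}$$
The family $\mathsf L=D'^2-\sum T_a^2$ differs from $\mathsf L_0$ by a bounded family in $\Psi^{3/2}_{1,1/2}$. It is thus uniformly elliptic on the microsupport of $Q$. Since $f=f(s)$ is invariant and oscillating, $\mathsf L^jf=D_\Phi^{2j}f+O(h^\infty)$. A microlocal parametrix for $\mathsf L^j$, together with (10), gives
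$$\|Qf\|_{2j}\le C_j(\|\mathsf L^jf\|+\|f\|)\le C_jh^{-a-4j/3}.$$
On the other hand, (12) gives $\|Qf\|_{-2j}\le C_jh^{-a+8j/5}$. Multiplying the two bounds,
$$\|Qf\|^2\le C_jh^{-2a+4j/15}\quad\text{for every }j.$$
Interpolation with (10) proves (13).

**Step 5: $f(s)$ stays on $\Sigma^+$.** Choose $Q$ as in Step 4 so that $I-Q$ is microsupported in the open cone where $P_-$ is microlocally $0$ or $I$. Then $[D'^2,P_-](I-Q)$ is a bounded family of smoothing operators. By (12), it sends $f(s)$ to $O(h^\infty)$. Combining this with (13) and Step 3,
$$(\partial_s+D_\Phi^2)P_-f=[D_\Phi^2,P_-]f=[D'^2,P_-]f+O(h^\infty)=O(h^\infty).$$
Duhamel's formula and (11) give $P_-f(s)=O(h^\infty)$, first in $L^2$ and then in every Sobolev norm by interpolation. Applying (13) to $I-P_+-P_-$, we conclude that
$$f(s)=P_+f(s)+O(h^\infty).\tag{14}$$

**Step 6: decay.** Apply the upper sign of (4) to $f(s)$, using (8), (12) and (14). Since $\nu^3\lambda^{-2}=O(h^{2/5})$, we obtain
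$$(t-C)\|f(s)\|^2\le\|D_\Phi f(s)\|^2+O(h^\infty).$$
For small $h$ it follows that
$$\frac{d}{ds}\|f(s)\|^2=-2\|D_\Phi f(s)\|^2\le-t\|f(s)\|^2+O(h^\infty).$$
As $e^{-t}=h$, this gives $\|f(M)\|\le Ch^{M/2-a}$. Interpolating with (10) for $k=2l$,
$$\|f(M)\|_l\le Ch^{M/4-a-l}.\tag{15}$$

**Step 7: conclusion.** Define
$$v=\int_0^M\bar\partial_\Phi^*f(s)\,ds,\qquad U_h=u-e^\Phi v.$$
Since $\bar\partial_\Phi f(s)=0$, we have $\bar\partial_\Phi v=f_0-f(M)$. Hence $\bar\partial_bU_h=e^\Phi f(M)$.

Fix an integer $k>m+\frac12\dim X$. By (9) and (10),
$$\|v\|_{C^m}\le C\|v\|_k\le Ch^{-a-k-1}.$$
Everywhere $|\nabla^je^\Phi|\le C_jh^{-j}e^\Phi$, and on $Y$ we have $e^\Phi\le h^{4N/5-\beta}$. So the $m$-jet of $e^\Phi v$ on $Y$ is
$$O\big(h^{4N/5-\beta-m-a-k-1}\big)=O\big(h^{2N/15-\beta-2m-k-2}\big).$$
This exponent does not involve $M$. Choose $N$ to make it positive.

Finally, $e^\Phi\le Ch^{-\beta}$ on $X$, so (15) gives
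$$\|\bar\partial_bU_h\|_l\le Ch^{M/4-a-2l-\beta}.$$
Choose $M$ to make this exponent positive too. ∎

## 6. Existence of Levi weights

The next lemma adapts Sibony's duality argument [Si, Proposition 2.1] and the maximum principle for supports of Levi currents [BM].

**Lemma 10.** *If $X$ has no Levi weight, there is a nonempty invariant compact set $K$ that has no barrier at any of its points. Here a barrier at $p\in K$ consists of an invariant open set $U\ni p$ and a real invariant function $\psi$, smooth near $\bar U$, such that*

- *$\mathcal H_\psi>0$ on nonzero null vectors over $U$, and*
- *$\psi<\psi(p)$ on $K\cap\partial U$.*

*Proof.* Let $\mathcal N$ be the compact set of unit null vectors. The functions $Z\mapsto\mathcal H_\psi(Z,Z)$, for real invariant $\psi\in C^\infty(X)$, form a subspace of $C(\mathcal N)$ containing no strictly positive function. By Hahn–Banach, some probability measure on $\mathcal N$ annihilates this subspace. Let $K$ be the union of the orbits that meet the projection of its support.

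Suppose there is a barrier at $p\in K$. Choose $c<\psi(p)$ with $\psi<c$ on $K\cap\partial U$. Let $\kappa$ be smooth and convex, with $\kappa=0$ on $(-\infty,c]$ and $\kappa'>0$ on $(c,\infty)$. Then
$$\mathcal H_{\kappa(\psi)}(Z,Z)=\kappa'\mathcal H_\psi(Z,Z)+2\kappa''|Z\psi|^2.$$
Multiply $\kappa(\psi)$ by an invariant cutoff supported in $U$ and equal to $1$ near $K\cap\bar U\cap\{\psi\ge c\}$. The Hessian of the product is nonnegative on $\mathcal N$ over $K$, and positive on $\mathcal N$ over $Gp$. Its integral is then positive, a contradiction. ∎

Let $\varrho_p$ denote the distance to $Gp$. The form $\mathcal H_{\varrho_p^2}$ is positive definite near $Gp$, because at a critical point $\mathcal H_\Phi(Z,Z)=2\nabla^2\Phi(Z,\bar Z)$.

We say that $p$ has *finite type* if the hypersurface $\zeta(S)\subset\mathbb C^{n+1}$ of Lemma 5 has finite D'Angelo type at $0$. This means that holomorphic curves through $0$ have bounded normalized order of contact with it. Finite type is determined by a finite jet [DA], and two choices of $\zeta$ differ by a formal biholomorphism. The notion is therefore intrinsic, and it is the usual one for real hypersurfaces.

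We use the following result.

**Catlin's theorem** [Ca, Theorem 9.2]. *Let $0$ be a boundary point of finite type of a smoothly bounded pseudoconvex domain $\{r<0\}$. There are $c,\epsilon>0$ and a neighbourhood $U_0$ of $0$ with the following property. For all small $\delta>0$ there is a smooth function $\eta_\delta$ on $U_0\cap\{-\delta<r<0\}$ with $|\eta_\delta|\le1$ and complex Hessian at least $c\delta^{-2\epsilon}$.*

*Proof of Theorem 2.* Suppose there is no Levi weight, and let $K$ be as in Lemma 10. We first show that $K$ contains no point $p$ of finite type.

Write $\zeta(S)=\{r=0\}$, where $r=F(x)-\operatorname{Im}w$ and $x=(z,\operatorname{Re}w)$. This hypersurface need not be pseudoconvex. However, the vectors $Z\zeta$ are complex tangent to it up to a flat error, and in (3) with $\eta=r$ we have $\mu(p)=-1$. So the Levi form of $r$ on unit complex tangent vectors is at least $-e(x)$, where $0\le e(x)=O(|x|^\infty)$.

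Choose a smooth convex $\kappa$, flat at $0$, with $\kappa'(|x|^2)>8e(x)$ for small $x\ne0$. To obtain $\kappa'$, take an increasing majorant that vanishes to infinite order and smooth it by multiplicative convolution. Put $\tilde r=r+\kappa(|x|^2)$.

The complex tangent spaces of $r$ and $\tilde r$ differ by $O(|x|\kappa')$, and the complex Hessian of $|x|^2$ is at least $\frac12$. Hence the Levi form of $\tilde r$ is at least
$$-e-C|x|\kappa'+\tfrac12\kappa',$$
which is positive for small $x\ne0$. Thus $\{\tilde r=0\}$ is pseudoconvex near $0$, and strictly so away from $0$. It has the same Taylor series as $\zeta(S)$, so it has finite type. It is the image of $\tilde\zeta=(z,w+i\kappa(|x|^2))$, and $\bar\partial_b\tilde\zeta$ is flat at $p$.

Intersect $\{\tilde r<0\}$ with a small ball and round the corner, along which both boundaries are strictly pseudoconvex. Apply Catlin's theorem to this domain. Translate $\eta_\delta$ by $\delta/2$ in the $\operatorname{Im}w$ direction, and mollify at a small multiple of the scale $\delta$. The resulting function, still called $\eta_\delta$, is defined near a fixed piece of $\{\tilde r=0\}$. It satisfies the same bounds, and also $\|\eta_\delta\|_{C^2}\le C\delta^{-2}$.

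On $U=\{\varrho_p<\delta^{\epsilon/2}\}$ consider the invariant function given on $S$ by
$$\psi=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\eta_\delta\circ\tilde\zeta\circ\gamma-3\delta^{-\epsilon}\varrho_p^2.$$
By (3), its Hessian on unit null vectors is at least $c'\delta^{-2\epsilon}-C\delta^{-\epsilon}-O(\delta^\infty)$, which is positive for small $\delta$. Moreover $\psi(p)\ge-1$, while $\psi\le-2$ on $\partial U$. If $p$ were in $K$, this would be a barrier. So $p\notin K$.

Thus $K/G$ is a nonempty countable compact metric space, and it has an isolated point $Gp$. Then $\varrho_p^2$, on a small tube $U$ with $K\cap\partial U=\emptyset$, is a barrier. This is a contradiction. ∎

## 7. Proofs of Theorem 1 and the corollaries

**(a)$\Rightarrow$(d).** Choose $j>m+\frac12\dim X$, and take $U_h$ from Proposition 9 with $l=2j+2$. Proposition 8 gives $f_h\in\mathcal O$ with $f_h-U_h\to0$ in $C^m$. Pick one point in each orbit of $Y$. The $m$-jets of $f_h$ at these points converge to those of $g$. The jets of elements of $\mathcal O$ form a linear subspace of a finite-dimensional space, so the limit is attained. Equivariance gives equality of jets on all of $Y$.

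**(d)$\Rightarrow$(b).** Take $V=\mathbb C$, with $g=0$ near one orbit and $g=1$ near another.

**Under (b), finitely many functions suffice.** Fix $k>\dim X$, and consider the Fréchet space of invariant smooth CR maps $X\to\mathbb C^k$. Let $C$ be a compact subset of the open set $\{(x,x'):Gx\ne Gx'\}$. The maps that separate all pairs in $C$ form an open set.

This set is also dense. Choose an invariant CR map $f:X\to\mathbb C^r$ that separates the pairs in a neighbourhood of $C$. Given $F$, consider the matrices $A\in\mathbb C^{k\times r}$ for which $F+Af$ identifies one of those pairs. They form the smooth image of a manifold of dimension $2\dim X+2kr-2k<2kr$, and so have measure zero.

By Baire's theorem, a single invariant CR map $F_0:X\to\mathbb C^k$ separates all orbits.

**(d)$\Rightarrow$(c).** Fix $p$, with stabilizer $\Gamma$. We use two standard facts [Br, Chapter 0]. First, some real representation of $G$ contains a vector $v$ with stabilizer exactly $\Gamma$; let $V_1$ be its complexification. Since $v$ is real, the map $\xi\mapsto\xi v$ is injective on $\mathfrak g\otimes\mathbb C$. Second, the $\Gamma$-module $T^{1,0}_pX\oplus\mathbb CT_p$ embeds in some representation $V_2$ of $G$.

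Using the slice, choose a smooth equivariant $g:X\to V_1\oplus V_2$ with $g(p)=(v,0)$, such that $dg_p$ vanishes on $T^{0,1}_pX$ and is the chosen inclusion on $T^{1,0}_pX\oplus\mathbb CT_p$. By equivariance, $dg_p$ is $\xi\mapsto(\xi v,0)$ on $\mathbb C\underline{\mathfrak g}$.

Lemma 5(i) and (d) give an equivariant CR map $f_p$ with the same 1-jet. It is injective on $Gp$. Its differential has kernel exactly $T^{0,1}X$ at $p$, and hence near $p$.

A finite direct sum of the $f_p$ has this kernel everywhere. It is an immersion, so it separates all pairs of distinct points in an open neighbourhood of the diagonal. The remaining pairs form a compact set, and each is separated by $F_0$ or by some $f_p$. Adjoining $F_0$ and finitely many more $f_p$ proves (c).

**(c)$\Rightarrow$(b)** is immediate.

**(b)$\Rightarrow$(a).** Suppose there is no Levi weight, and take $K$ from Lemma 10. Let $p$ maximize $|F_0|$ on $K$, and put $\psi_0=\operatorname{Re}\langle F_0,F_0(p)\rangle$. Since $F_0$ separates orbits, $\psi_0<\psi_0(p)$ on $K\setminus Gp$. By (3), $\mathcal H_{\psi_0}$ vanishes on null vectors. So on a small tube around $Gp$, the function $\psi_0+\varepsilon\varrho_p^2$ is a barrier for small $\varepsilon>0$. This contradiction completes the proof of Theorem 1. ∎

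*Proof of Corollary 3.* Apply Theorems 1 and 2 with $G=\{1\}$. It remains to prove necessity in dimension three. If $F$ is a CR embedding, then $|F|^2$ is a Levi weight by (3). Baracco [Ba] proved that $\bar\partial_b$ has closed range on every smooth compact connected pseudoconvex-oriented CR submanifold of $\mathbb C^N$ of hypersurface type. Apply this to each component. ∎

*Proof of Corollary 4.* Let $E$ have rank $r$. Choose a Hermitian metric and a unitary connection extending $\bar\partial_E$. On the unitary frame bundle, take the horizontal lifts of $T^{0,1}X$ and $T$. The lift of $T^{0,1}X$ is involutive because $\bar\partial_E^2=0$. So the frame bundle satisfies (1) with $G=U(r)$. It is pseudoconvex, and the Levi weight of $X$ pulls back to it. Its equivariant CR maps to $\mathbb C^r$ are the CR sections of $E$. By Lemma 5(i) and Theorem 1(d), these take any prescribed value at any prescribed point. ∎

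## References

[Ba] L. Baracco, *The range of the tangential Cauchy–Riemann system on a CR embedded manifold*, arXiv:1105.3500; Invent. Math. 190 (2012).

[BM] F. Bianchi, S. Mongodi, *On minimal kernels and Levi currents on weakly complete complex manifolds*, arXiv:2102.05328.

[BdM] L. Boutet de Monvel, *Intégration des équations de Cauchy–Riemann induites formelles*, Séminaire Goulaouic–Lions–Schwartz 1974–1975, Exp. 9.

[Br] G. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

[Ca] D. Catlin, *Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains*, Ann. of Math. 126 (1987), 131–191.

[Che] P. Chernoff, *Essential self-adjointness of powers of generators of hyperbolic equations*, J. Funct. Anal. 12 (1973), 401–414.

[Cho] S. Cho, *Embedding of pseudoconvex CR manifolds of Levi-forms with one degenerate eigenvalue*, Pacific J. Math. 207 (2002), 311–344.

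[Chr] M. Christ, *Embedding compact three-dimensional CR manifolds of finite type in $\mathbb C^n$*, Ann. of Math. 129 (1989), 195–213.

[DA] J. D'Angelo, *Real hypersurfaces, orders of contact, and applications*, Ann. of Math. 115 (1982), 615–637.

[FH] K. Fritsch, P. Heinzner, *Equivariant embeddings of strongly pseudoconvex Cauchy–Riemann manifolds*, arXiv:2002.00219.

[FHH] K. Fritsch, H. Herrmann, C.-Y. Hsiao, *$G$-equivariant embedding theorems for CR manifolds of high codimension*, arXiv:1810.09629.

[HS] C.-Y. Hsiao, N. Savale, *Bergman–Szegő kernel asymptotics in weakly pseudoconvex finite type cases*, arXiv:2009.07159.

[HY] C.-Y. Hsiao, C. J. Yang, *Semi-classical Szegő kernel asymptotics on CR manifolds of high codimension*, arXiv:2610.25255.

[KR] T. V. Khanh, A. Raich, *The Kohn–Laplace equation on abstract CR manifolds: global regularity*, arXiv:1612.07445.

[Ko] J. J. Kohn, *The range of the tangential Cauchy–Riemann operator*, Duke Math. J. 53 (1986), 525–545.

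[Ni] A. Nicoara, *Global regularity for $\bar\partial_b$ on weakly pseudoconvex CR manifolds*, Adv. Math. 199 (2006), 356–447.

[Si] N. Sibony, *Levi problem in complex manifolds*, arXiv:1610.07768.

[Ta] M. Taylor, *Pseudodifferential Operators*, Princeton University Press, 1981.
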